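# Two counterexamples with countable networks: Ceder's M₃–M₁ problem and Arhangel'skii's dimension problem for groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a zero-dimensional stratifiable $\aleph_0$-space with no $\sigma$-closure-preserving base, and not even such a $\pi$-base. We also construct a stratifiable abelian topological group $G$ with a countable network for which $\dim G=1$ and $\operatorname{ind}G=\operatorname{Ind}G=2$. The group is a $\mathfrak P_0$-space and has a $\mathfrak G$-base satisfying condition $(\mathbf D)$. Both constructions are in ZFC.

## 1. Introduction

Gabriyelyan and Kąkol [GK] study the hierarchy

$$\text{separable metrizable}\ \Rightarrow\ \mathfrak P_0\text{-space}\ \Rightarrow\ \aleph_0\text{-space}\ \Rightarrow\ \text{cosmic},$$

and show that a Baire group in any of these classes is metrizable. The underlying question is how much of the theory of metric spaces survives in such generalized metric spaces and groups. We treat two old instances of it, one about bases and one about dimension.

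### Bases

A family of sets is *closure-preserving* if, for every subfamily, the closure of the union is the union of the closures. A regular space is $M_1$ if it has a $\sigma$-closure-preserving base. Ceder [Ce] introduced classes $M_1\subseteq M_2\subseteq M_3$ in 1961 and asked whether they coincide. The $M_3$-spaces are now called *stratifiable*.

Gruenhage and Junnila proved that $M_3=M_2$. A stratifiable space is known to be $M_1$ in each of the following cases (see the survey [G2]):

- every point has a closure-preserving open local base (Itō);
- it is a $\mu$-space (Mizokami);
- it is sequential (Mizokami, Shimane and Kitamura).

A counterexample was announced in a 2018 preprint [N]. I have not checked that construction and do not use it. The problem is still listed as open in the 2026 preprint [L].

**Theorem A.** *There is a nonempty zero-dimensional stratifiable $\aleph_0$-space $X$ with the following property. For every $\sigma$-closure-preserving family $\mathcal U$ of nonempty open subsets of $X$, some continuous $f\colon X\to\mathbb R$ is unbounded on every member of $\mathcal U$.*

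*In particular, $X$ is not $M_1$, and no point of $X$ has a $\sigma$-closure-preserving local $\pi$-base.*

Thus a stratifiable space need not be a $\mu$-space. Also, every stratifiable space is the image of an $M_1$-space under a perfect retraction [HJ]. So the class $M_1$ is preserved neither by closed subspaces nor by perfect maps.

### Dimension

Arhangel'skii asked whether $\dim G=\operatorname{ind}G=\operatorname{Ind}G$ for every topological group $G$ with a countable network. This is Problem 1 in [DS]; see also [AM].

The equalities hold for locally compact groups (Pasynkov). Shakhmatov found a Lindelöf $\Sigma$ group for which they fail (see [DS]). For *spaces* with a countable network, counterexamples were given by Delistathis and Watson under CH, by Dow and Hart [DH] under a form of Martin's axiom, and by Charalambous [Ch] in ZFC. Oka [O] proved $\dim=\operatorname{Ind}$ for a large subclass of the stratifiable spaces and asked whether it holds for all of them.

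**Theorem B.** *There is an abelian topological group $G$ with a countable network such that*
$$\dim G=1,\qquad \operatorname{ind}G=\operatorname{Ind}G=2.$$
*Moreover, $G$ is stratifiable, is a $\mathfrak P_0$-space, and has a $\mathfrak G$-base satisfying $(\mathbf D)$.*

This answers both questions negatively, within the narrowest class of separable groups that [GK] studies beyond the metrizable ones.

Theorem B contradicts the main claim of [L], that $\dim=\operatorname{Ind}$ for all stratifiable spaces. The proof there has a gap. Its Construction 3.4 deduces $\rho(y_i,z)\ge|1/i-1/k|$ from $\rho(y_i,y)\ge1/i$ and $\rho(y,z)\le1/k$. This deduction is valid only for $i\le k$, but it is used for $i>k$.

Section 3 proves Theorem A and Section 4 proves Theorem B. The two proofs are independent.

## 2. Preliminaries

We write $\mathbb N=\{1,2,\dots\}$. A regular space is *cosmic* if it has a countable network. It is an *$\aleph_0$-space* if it has a countable family $\mathcal N$ such that, whenever a compact set $K$ lies in an open set $U$, some finite union of members of $\mathcal N$ lies between $K$ and $U$.

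A network $\mathcal N$ at $x$ is a *$cp$-network at $x$* if, whenever $x\in\overline M\setminus M$ and $U$ is a neighbourhood of $x$, some $N\in\mathcal N$ has $x\in N\subseteq U$ and $N\cap M$ infinite. A *$\mathfrak P_0$-space* is a regular space with a countable family that is a $cp$-network at every point. By [GK, Theorem 1.6], a separable group with a countable $cp$-network at the identity is a $\mathfrak P_0$-space.

A *$\mathfrak G$-base* is a base $\{U_\alpha:\alpha\in\mathbb N^{\mathbb N}\}$ at the identity that decreases as $\alpha$ increases coordinatewise. Put
$$D_k(\alpha)=\bigcap\{U_\beta:\beta_i=\alpha_i\text{ for all }i\le k\}.$$
Condition $(\mathbf D)$ says that $U_\alpha=\bigcup_kD_k(\alpha)$ for every $\alpha$.

**Stratifiability.** We use the standard characterization [G1, §5]. A $T_1$-space is stratifiable if and only if its points $y$ have open neighbourhoods $g_1(y)\supseteq g_2(y)\supseteq\cdots$ such that

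**(S)** if $H$ is closed and $x\notin H$, then $x\notin\overline{g_n[H]}$ for some $n$.

Here $g_n[H]=\bigcup_{y\in H}g_n(y)$. Stratifiable spaces are regular, and their subspaces are stratifiable.

It suffices to check (S) for complements of members of a subbase. Hence the topology generated by countably many stratifiable topologies on one set is stratifiable: if $g^i_n$ works for the $i$-th topology, use $\bigcap_{i\le n}g_n^i(y)$.

**Dimension.** We use the following facts from [E].

- Cosmic spaces are hereditarily Lindelöf and hereditarily normal. For them $\operatorname{ind}=\operatorname{Ind}$, and $\dim=0$ is equivalent to $\operatorname{ind}=0$.
- For separable metrizable spaces the three dimensions agree. A subspace of the limit of an inverse sequence of such spaces of dimension at most $1$ has dimension at most $1$.

A *partition* between disjoint closed sets $C_0,C_1$ is the complement of $V_0\cup V_1$, where $V_j\supseteq C_j$ are disjoint open sets.

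## 3. A stratifiable space that is not M₁

The space will have a tree of closed sets, called blocks, each nowhere dense in its parent. We arrange that a regular closed set meeting a block must also meet a "later" block with the same parent. Given a closure-preserving family, we then build a continuous function that gains a fixed amount at each such passage.

### 3.1. Words and blocks

A *letter* is a pair $(k,a)\in\mathbb N^2$, with *level* $k$ and *label* $a$. A *word* is a finite, possibly empty, sequence of letters in which the first letter has level $1$ and the level rises by at most $1$ from each letter to the next. The level may fall by any amount.

Let $T$ be the set of words. Let $\ell(s)$ be the level of the last letter of $s$, with $\ell(\emptyset)=0$. We write $\preceq$ and $\prec$ for the initial segment and proper initial segment relations.

A word $v$ is *inside* $s$ if $s\prec v$ and all letters of $v$ after $s$ have level greater than $\ell(s)$. If also $\ell(v)=\ell(s)+1$, then $v$ is a *child* of $s$.

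Let $X$ be the set of infinite sequences of letters whose initial segments are words and whose levels tend to infinity. For $s\in T$ put
$$[s]=\{x\in X:s\prec x\},$$
$$F_s=\{x\in[s]:\text{all letters of }x\text{ after }s\text{ have level}>\ell(s)\}.$$
We call $F_s$ a *block of depth* $\ell(s)$. There are countably many blocks. If $c$ is a child of $s$, then $F_c\subseteq F_s$, and we call $F_s$ the *parent* of $F_c$.

For $x\in X$ and $k\ge1$, let $x^k$ be the initial segment of $x$ ending with its last letter of level at most $k$. That letter has level exactly $k$. Put $x^0=\emptyset$. Then $x^{k+1}$ is a child of $x^k$, so $|x^k|\ge k$. The set $F_k(x):=F_{x^k}$ is the unique block of depth $k$ containing $x$.

Conversely, take an infinite sequence of words, each a child of the preceding one. Their union is a point $y\in X$, and each word $s$ of the sequence equals $y^{\ell(s)}$.

### 3.2. The first topology

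Call $f\colon T\to[0,\infty)$ *admissible* if it satisfies the following conditions.

- **(A1)** If $s\preceq t$, then $f(s)\le f(t)$.
- **(A2)** If $k\ge1$ and $t$ is obtained from $s$ by appending letters of level greater than $k$, then $f(t)\le f(s)+2^{-k}$.
- **(A3)** For every $s$, we have $f(t)=f(s)$ for all but finitely many one-letter extensions $t$ of $s$.
- **(A4)** For every $x\in X$, the number $f(x):=\sup_{t\prec x}f(t)$ is rational.

By (A1) and (A2),
$$f(x^k)\le f(x)\le f(x^k)+2^{-k}\qquad(k\ge1).\tag{1}$$

For a nonempty word $v$, let $\chi_v(t)=1$ if $v\preceq t$, and $\chi_v(t)=0$ otherwise. Then $2^{1-\ell(v)}\chi_v$ is admissible. Indeed, appending letters of level greater than $k$ can change its value only if $\ell(v)>k$.

Let $\tau_0$ be the weakest topology on $X$ making all admissible functions continuous, and let $\operatorname{cl}_0$ be its closure operator. All sets $[s]$ are clopen, so $\tau_0$ is Hausdorff. It is zero-dimensional by (A4). Each set $\{f>r\}$ is a union of sets $[s]$, so the sets $[s]$ and $\{f<r\}$ form a subbase.

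**Lemma 1.** *In the topology $\tau_0$:*

*(a) the neighbourhoods $g_n(y)=[y^n]$ satisfy (S);*

*(b) blocks are closed, and every neighbourhood of $x$ contains $F_k(x)$ for all large $k$;*

*(c) every block of positive depth is nowhere dense in its parent.*

*Proof.* (a) If $H=X\setminus[s]$, then $g_n[H]=H$ for $n\ge|s|$. If $H=\{f\ge r\}$, then (1) shows that $g_n[H]$ lies in the closed set $\{f\ge r-2^{-n}\}$.

(b) If $y\notin F_s$, a finite initial segment of $y$ witnesses this. For the second assertion, $F_k(x)\subseteq[x^k]$, and $f\le f(x)+2^{-k}$ on $F_k(x)$ by (1).

(c) Fix $x$ and $k\ge1$. Take a basic neighbourhood $[s]\cap\bigcap_{j\le m}\{f_j<r_j\}$ of $x$, where we may assume $x^k\preceq s$. Since $\ell(s)\ge k$, we can append to $s$ letters of levels $k,k+1,k+2,\dots$. By (A3), their labels can be chosen so that no $f_j$ increases. The resulting point lies in the given neighbourhood and in $F_{k-1}(x)\setminus F_k(x)$. ∎

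### 3.3. The final topology

Let $F$ be a block. Call $C\subseteq X\setminus F$ *$F$-thin* if $C$ is relatively $\tau_0$-closed in $X\setminus F$ and $F\cap\operatorname{cl}_0C$ is nowhere dense in $(F,\tau_0)$. Finite unions of $F$-thin sets are $F$-thin.

Let $\tau_F$ be generated by $\tau_0$ and the complements of the $F$-thin sets. Let $\tau$ be generated by all the $\tau_F$. **The space of Theorem A is $(X,\tau)$.** For the rest of Section 3, bars and unqualified topological terms refer to $\tau$.

If $C$ is $F$-thin and $x\notin C\cup F$, then $x\notin\operatorname{cl}_0C$. Therefore a base at $x$ consists of the sets
$$V\setminus(C_1\cup\dots\cup C_r),\qquad x\in V\in\tau_0,\quad r\ge0,\quad C_j\text{ is }F_j(x)\text{-thin}.\tag{2}$$
The $C_j$ miss $F_r(x)$, so Lemma 1(b) holds for $\tau$ as well. In particular, the blocks form a countable network for both topologies.

**Lemma 2.** *$(X,\tau)$ is a zero-dimensional stratifiable $\aleph_0$-space.*

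*Proof.* Fix a block $F$. For $y\notin F$, let $n(y)$ be the least $n\ge1$ with $[y|n]\cap F=\emptyset$, and put $h(y)=g_{n(y)}(y)$. Then $h(y)\subseteq[y|n(y)]\subseteq X\setminus F$.

The $\tau_0$-open set $O_m=\bigcup_{x\in F}[x|m]$ contains $F$ and misses $h(y)$ whenever $n(y)\le m$. So for $C\subseteq X\setminus F$ we have $h[C]\cap O_m\subseteq g_m[C]$. By Lemma 1(a),
$$F\cap\operatorname{cl}_0h[C]\subseteq\bigcap_m\operatorname{cl}_0g_m[C]=\operatorname{cl}_0C.$$
Hence, if $C$ is $F$-thin, so is $C^*=(\operatorname{cl}_0h[C])\setminus F$.

*Stratifiability.* Put $g_n^F(y)=g_n(y)$ for $y\in F$, and $g_n^F(y)=g_n(y)\cap h(y)$ otherwise. We check (S) for $\tau_F$. Lemma 1(a) handles all cases in which $x\notin\operatorname{cl}_0H$. The only remaining subbasic case is that $H$ is $F$-thin and $x\in F$. Then $g_1^F[H]$ lies in the $\tau_F$-closed set $H^*$, which misses $x$. Thus every $\tau_F$ is stratifiable, and so is $\tau$.

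*Zero-dimensionality.* Let $C$ be $F$-thin. The space $(X\setminus F,\tau_0)$ is cosmic and zero-dimensional, so it has a clopen subset $C'$ with $C\subseteq C'\subseteq h[C]$. This set is $\tau_0$-open and $F$-thin, hence $\tau$-clopen. So every neighbourhood (2) contains a clopen one.

*The $\aleph_0$ property.* Let $K$ be compact. It is metrizable, because the sets $[s]$ generate a coarser metrizable topology. No sequence outside a block $F$ converges to a point of $F$: by Lemma 1(c) its range would be $F$-thin, hence closed. So every block has relatively open intersection with $K$. Consequently, if $U\supseteq K$ is open, finitely many blocks contained in $U$ cover $K$. ∎

**Lemma 3.** *Let $Q$ be a block with parent $P$. If $U\in\tau$ meets $Q$, then some $V\in\tau_0$ meets $Q$ and satisfies $V\cap P\subseteq U$. In particular, $Q$ is nowhere dense in $(P,\tau)$.*

*Proof.* Let $k$ be the depth of $Q$. Among all points $x\in U\cap Q$ and their neighbourhoods (2) contained in $U$, choose a pair with $r$ minimal.

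Suppose $r\ge k$. Since $C_r$ is $F_r(x)$-thin, there is a point
$$x'\in (V\cap F_r(x))\setminus\operatorname{cl}_0C_r.$$
Then $x'\in Q$, and $F_j(x')=F_j(x)$ for $j\le r$. So
$$(V\setminus\operatorname{cl}_0C_r)\setminus(C_1\cup\dots\cup C_{r-1})$$
is a neighbourhood of $x'$ of the form (2) contained in $U$. This contradicts minimality.

Thus $r\le k-1$, and all the $C_j$ miss $P=F_{k-1}(x)$. Hence $V\cap P\subseteq U$. The last assertion now follows from Lemma 1(c). ∎

The next lemma is the reason for introducing thin sets. Recall that a set is *regular closed* if it is the closure of an open set.

**Lemma 4.** *Let $B\subseteq X$ be regular closed. Then $B\cap F$ is regular closed in $F$ for every block $F$. Moreover, if $Q$ is a block with parent $P$, then*
$$B\cap P=\overline{(B\cap P)\setminus Q}.\tag{3}$$

*Proof.* We use induction on depth, starting with $F_\emptyset=X$. Suppose $B\cap P$ is regular closed in $P$. Then (3) holds, because $Q$ is nowhere dense in $P$. It remains to show that $B\cap Q$ is regular closed in $Q$.

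For $A\subseteq P$, let $I(A)$ be the interior of $Q\cap\operatorname{cl}_0A$ in $(Q,\tau_0)$. We claim that
$$I(A)\subseteq\overline A.\tag{4}$$
Let $U\in\tau$ meet $I(A)$. Shrinking $U$, we may assume that $\emptyset\ne U\cap Q\subseteq I(A)$. Take $V$ as in Lemma 3. Then $\emptyset\ne V\cap Q\subseteq\operatorname{cl}_0A$, so $V$ meets $A$. Since $V\cap A\subseteq V\cap P\subseteq U$, the set $U$ meets $A$. This proves (4).

Put $W=(B\cap P)\setminus Q$. The set $I(W)$ is open in $Q$, and it is contained in $B\cap Q$ by (4). We show that it is dense in $B\cap Q$.

Otherwise, by regularity, some $x\in B\cap Q$ has an open neighbourhood $U$ with $\overline U\cap I(W)=\emptyset$. By (4),
$$I(W\cap U)\subseteq I(W)\cap\overline U=\emptyset.$$
So $\operatorname{cl}_0(W\cap U)\setminus Q$ is $Q$-thin, and therefore closed. It contains $W\cap U$ and misses $x$. Hence $x\notin\overline W$, contrary to (3). ∎

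### 3.4. Closure-preserving families

Let $s$ be a nonempty word. An admissible function $f$ is *carried by* $s$ if

- $f(\emptyset)=0$ and $f\le2^{-\ell(s)}$, and
- $f(v)=f(v^-)$ for every nonempty word $v$ not inside $s$, where $v^-$ is $v$ without its last letter.

In that case $f(t)=0$ unless $s\prec t$. Such a function *catches* a set $B\subseteq X$ if either $B\cap F_s=\emptyset$, or $f(x)=2^{-\ell(s)}$ for some $x\in B\cap F_s$.

**Lemma 5.** *Let $s\in T$ and $j=\ell(s)+1$. For each child $c$ of $s$, let $f_c$ be carried by $c$. Put $f=\sum_cf_c$.*

*(a) The function $f$ satisfies (A1), (A3) and (A4), and it satisfies (A2) for all $k\ge j$.*

*(b) Let $B$ be a regular closed set meeting $F_s$, and let $n\in\mathbb N$. If $f_c$ catches $B$ whenever $|c|\ge n$, then $f$ is unbounded on $B\cap F_s$.*

*Proof.* (a) At a word or a point, only those $c$ that are proper initial segments of it contribute to the sum. There are finitely many of these, since a point has finitely many letters of level $j$. This gives (A1) and (A4). At the one-letter extensions of a word $u$, only the $c\preceq u$ contribute. This gives (A3).

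Let $t$ be obtained from $u$ by appending letters of level greater than $k$, where $k\ge j$. If $f_c(t)\ne f_c(u)$, some word $v$ with $u\prec v\preceq t$ is inside $c$. Then $t$ is inside $c$, so $c$ ends with the last letter of $t$ of level at most $j$. Thus at most one summand changes, and (A2) follows.

(b) Let $x\in B\cap F_s$, and take any $t$ with $x^j\preceq t\prec x$ and $|t|\ge n$. By (3), there is a point
$$x'\in (B\cap F_s\cap[t])\setminus F_j(x).$$
This point has a letter of level at most $j$ after $x^j$, and that letter must come after $t$. So $c=(x')^j$ is a child of $s$ with $t\prec c$, and $B$ meets $F_c$.

Choose $x''\in B\cap F_c$ with $f_c(x'')=2^{-j}$. Since $t\prec x''$ and $f_c(t)=0$, we get
$$f(x'')\ge f(t)+2^{-j}.$$
Taking suprema over $t$ and $x$ gives $\sup_{B\cap F_s}f\ge\sup_{B\cap F_s}f+2^{-j}$. So the supremum is infinite. ∎

**Lemma 6.** *Let $\mathcal B$ be a closure-preserving family of regular closed sets. Every nonempty word carries a function that catches all members of $\mathcal B$.*

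*Proof.* Call a nonempty word *good* if it carries such a function, and *bad* otherwise.

Suppose that all children $c$ of a nonempty word $s$ are good, with functions $f_c$. Put
$$f=\min\Big\{2^{-\ell(s)},\ \sum_cf_c\Big\}.$$
Condition (A2) is automatic for $k\le\ell(s)$, so $f$ is admissible by Lemma 5(a). It is carried by $s$, because a word inside a child of $s$ is inside $s$. It catches every member of $\mathcal B$ by Lemma 5(b). So $s$ is good.

Thus every bad word has a bad child. If a bad word exists, we obtain a point $y\in X$ such that $y^k$ is bad for all large $k$. Since $\mathcal B$ is closure-preserving,
$$N=X\setminus\bigcup\{B\in\mathcal B:y\notin B\}$$
is an open neighbourhood of $y$. Choose $k$ such that $y^k$ is bad and $F_k(y)\subseteq N$. Every member of $\mathcal B$ that meets $F_k(y)$ then contains $y$.

Let $v$ be the initial segment of $y$ one letter longer than $y^k$. Then $\ell(v)=k+1$. The function $2^{-k}\chi_v$ is carried by $y^k$ and takes the value $2^{-k}$ at $y$. Hence $y^k$ is good, a contradiction. ∎

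**Proof of Theorem A.** By Lemma 2, only the assertion about $\mathcal U$ remains. The closures of the members of $\mathcal U$ form a family $\bigcup_n\mathcal B_n$ of nonempty regular closed sets, with each $\mathcal B_n$ closure-preserving. Taking finite unions, we may assume $\mathcal B_n\subseteq\mathcal B_{n+1}$.

For each child $c$ of the empty word, Lemma 6 gives a function $f_c$ carried by $c$ that catches all members of $\mathcal B_{|c|}$. Apply Lemma 5 with $s=\emptyset$. By (a), $f=\sum_cf_c$ is admissible, hence continuous. By (b), it is unbounded on $\overline U$, and so on $U$, for every $U\in\mathcal U$.

Finally, for any $x\in X$, the neighbourhood $\{f<f(x)+1\}$ contains no member of $\mathcal U$. ∎

## 4. A group with non-coinciding dimensions

As in [DH], the aim is to place a set of positive dimension in every boundary. We find these sets by Erdős's argument [Er]. The covering dimension is kept low by a transfinite choice of generators, in the spirit of [AK] and [K].

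### 4.1. The ambient group

Let $\Gamma=\mathbb N^2$ and $\Gamma_n=\{1,\dots,n\}^2$. Let $\mathcal I$ be the ideal of subsets of $\Gamma$ that meet every column $\{n\}\times\mathbb N$ in a finite set.

Let $Z$ consist of the vectors in $\ell_2(\Gamma)$ with all coordinates rational, and let $Z_0$ consist of the finitely supported ones. Write $e_a$ for the unit vectors. Put $E=\mathbb R^2\times Z$, a vector space over $\mathbb Q$. Give $E$ the group topology defined by the seminorms
$$p_A(\xi,z)=\big(|\xi|^2+\|z|_A\|^2\big)^{1/2},\qquad A\in\mathcal I.$$
This topology is Hausdorff and coarser than the separable Hilbert norm topology. So $E$ is cosmic.

**Lemma 7.** *Every subgroup $G$ of $E$ is a stratifiable $\mathfrak P_0$-space with a $\mathfrak G$-base satisfying $(\mathbf D)$.*

*Proof.* For $y=(\eta,w)\in E$, let $m\ge n$ be least with $\|w|_{\Gamma\setminus\Gamma_m}\|<1/n$. Put $g_n(y)=\{u:p_{\Gamma_m}(u-y)<1/n\}$. For $x=(\xi,z)$ and $u\in g_n(y)$, splitting the coordinates at $\Gamma_m$ gives
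$$p_A(y-x)\le p_A(u-x)+2/n+\|z|_{\Gamma\setminus\Gamma_n}\|.$$
So if $p_A(\cdot-x)\ge r>0$ on $H$, then $p_A(\cdot-x)\ge r/2$ on $g_n[H]$ for large $n$. This proves (S) for $E$, so $G$ is stratifiable.

Put $A(\alpha)=\{(n,m):m\le\alpha_n\}$ and $U_\alpha=\{x\in G:p_{A(\alpha)}(x)<1/\alpha_1\}$. These sets form a $\mathfrak G$-base. Condition $(\mathbf D)$ holds because the norm of a fixed vector on the columns beyond the $k$-th tends to $0$.

The countably many sets $D_k(\alpha)$ form a $cp$-network at $0$. This consequence of $(\mathbf D)$ goes back to [GKL]; here is a proof. Let $0\in\overline M\setminus M$, and suppose that for some $\alpha$ all the sets $M\cap D_k(\alpha)$ are finite. For $x\in M\cap U_\alpha$, let $k(x)$ be least with $x\in D_{k(x)}(\alpha)$. Choose $\beta^x$ that agrees with $\alpha$ below $k(x)$ and has $x\notin U_{\beta^x}$. The map $x\mapsto k(x)$ is finite-to-one, so $\alpha$ and all the $\beta^x$ have a common upper bound $\gamma$. Then $U_\gamma\cap M=\emptyset$, a contradiction.

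Since $G$ is separable, it is a $\mathfrak P_0$-space by [GK, Theorem 1.6]. ∎

### 4.2. Upper bounds

**Lemma 8.** *Let $G$ be a subgroup of $E$. Suppose that for each $A\in\mathcal I$ there is a zero-dimensional set $N_A\subseteq\mathbb R^2$ such that*
$$(\xi,z)\in G\ \text{ and }\ p_A(\xi,z)\in\mathbb Q\quad\Longrightarrow\quad\xi\in N_A.\tag{5}$$
*Then $\dim G\le1$ and $\operatorname{ind}G\le2$.*

*Proof.* Let $G_A$ be the projection of $G$ into the Hilbert space $\mathbb R^2\times\ell_2(A)$. On a Hilbert sphere, the norm topology is the coordinatewise topology. So the spheres in $G_A$ of rational radius about $0$ embed in the zero-dimensional space $N_A\times\mathbb Q^A$. By homogeneity, $\dim G_A=\operatorname{ind}G_A\le1$.

Take a finite open cover of $G$. Since $G$ is hereditarily Lindelöf, the cover is open in the topology defined by some sequence $p_{A_n}$ with $\Gamma_n\subseteq A_n\subseteq A_{n+1}$. In this coarser topology, $G$ embeds in $\varprojlim G_{A_n}$ and so has dimension at most $1$. The cover therefore has a finite open refinement with no point in more than two members. Hence $\dim G\le1$.

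For the second bound it suffices to show that $Y=\{x\in G:p_A(x)=r\}$ has $\operatorname{ind}Y\le1$ for rational $r>0$. The coordinatewise topology $\sigma$ on $Y$ is coarser than its given topology. By (5), $\sigma$ has a countable clopen base. Choose a countable network $\{B_i\}$ for $Y$ consisting of traces of closed Hilbert norm balls. These sets are $\sigma$-closed.

Fix $y\in Y$, $A'\in\mathcal I$ and $\varepsilon>0$. On $Y$ define
$$p(x)=p_{A'}(x-y),\qquad \psi=\varepsilon+\varepsilon\sum_{i\ge1}3^{-i}\mathbf 1_{Y\setminus B_i}.$$
Both functions are nonnegative and $\sigma$-lower semicontinuous. So they are limits of increasing sequences $(q_n)$ and $(\psi_n)$, respectively, of $\sigma$-locally constant functions, with $\psi_n\ge\varepsilon$. The set
$$R=\{x\in Y:q_n(x)\le\psi_n(x)\text{ for all }n\}$$
is closed, and
$$\{p\le\varepsilon\}\subseteq R\subseteq\{p\le\psi\}\subseteq\{p\le2\varepsilon\}.$$

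Suppose $x\in R$ and $p(x)<\psi(x)$. Choose $m$ with $p(x)<\psi_m(x)$. Since $p$ is continuous in the given topology, this inequality persists near $x$. It implies $q_n\le\psi_n$ for all $n\ge m$. The finitely many remaining inequalities persist by local constancy. So $x$ is interior to $R$.

It follows that $\psi=p$ on $\partial R$, so $\psi|_{\partial R}$ is continuous. The map $(b_i)\mapsto\sum3^{-i}b_i$ embeds $\{0,1\}^{\mathbb N}$ in $\mathbb R$. Hence every $B_i\cap\partial R$ is clopen in $\partial R$, and these sets form a base. So $\operatorname{ind}\partial R\le0$, which gives $\operatorname{ind}Y\le1$. ∎

### 4.3. Intersections of partitions

For $A\in\mathcal I$ and $i\in\{0,1\}$, choose nonzero linear functionals $\lambda_{A,i}$ on $\mathbb R^2$ with pairwise distinct kernels. This is possible since $|\mathcal I|=\mathfrak c$. Regard them as functions on $E$ through its first factor.

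An *obstacle* is a set of the form
$$\{x\in E:\lambda_{A,i}(x+h)=c,\ \ p_A(x+h)=r\},\qquad h\in E,\quad c,r\in\mathbb R.\tag{6}$$
A set is *large* if it cannot be covered by fewer than $\mathfrak c$ obstacles.

**Lemma 9.** *Let $O_0,O_1\subseteq E$ be disjoint open sets, both meeting $\mathbb R^2\times\{0\}$. Put $S=E\setminus(O_0\cup O_1)$. There are disjoint closed sets $C_0,C_1\subseteq E$ such that $S\cap S'$ is large for every partition $S'$ between them.*

*Proof.* We begin with two observations. The first is immediate from the definition of the topology.

**(F)** If $(\xi,z)\in O_j$, there is $K\in\mathcal I$ such that $(\xi,z+w)\in O_j$ for every $w\in Z$ vanishing on $K$.

For the second, fix positive rationals $\delta_n\to0$ with $\sum\delta_n^2=\infty$. Suppose that $\Lambda=\{a_n:n\in\mathbb N\}$, with $a_n$ in the $n$-th column, and that $\varepsilon>0$. Let $Z_\Lambda$ be the set of $z\in Z$ supported on $\Lambda$ with $z(a_n)\in\{0,\delta_n\}$ for all $n$, with the norm topology. Since $\Lambda\in\mathcal I$, the sets
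$$C_0=\{(\xi,w):w|_\Lambda=0\},\qquad C_1=\{(\xi,w):\|w|_\Lambda\|\ge\varepsilon\}$$
are closed.

**(E)** Let $\varphi\colon Z_\Lambda\to E$ be continuous, and suppose that the second component of $\varphi(z)$ agrees with $z$ on $\Lambda$. Then every partition $S'$ between $C_0$ and $C_1$ contains a point $\varphi(z)$ with $\|z\|\le\varepsilon$.

To prove (E), let $V_0\supseteq C_0$ be the corresponding side of $S'$, and put $V=\varphi^{-1}(V_0)$. This open set contains $0$, and its elements have norm less than $\varepsilon$. Start at $0$. At step $n$, add $\delta_ne_{a_n}$ if the result lies in $V$, and otherwise reject the step. The resulting sequence converges to some $z\in\overline V$. Since $\sum\delta_n^2=\infty$, infinitely many steps are rejected. The rejected points also converge to $z$, so $z\notin V$. Hence $\varphi(z)\in\overline{V_0}\setminus V_0\subseteq S'$.

We now choose $\Lambda$ and $\varepsilon$, distinguishing two cases.

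**Case 1.** *There are a nondegenerate segment $J\subseteq\mathbb R^2$, a vector $z_0\in Z_0$, a set $K\in\mathcal I$ and $\varepsilon>0$ such that $J\times\{z_0+w\}\subseteq S$ for every $w\in Z_0$ that vanishes on $K$ and has $\|w\|\le\varepsilon$.*

At most one functional $\lambda_{A,i}$ is constant on $J$. Let $A^*$ be the corresponding set, or $\emptyset$ if there is none. Choose $\Lambda$ disjoint from $K\cup A^*\cup\operatorname{supp}z_0$.

Given $S'$, apply (E) to $z\mapsto(\xi,z_0+z)$ for each $\xi\in J$. We obtain points $x_\xi=(\xi,z_0+z_\xi)\in S'$ with $\|z_\xi\|\le\varepsilon$. They lie in $S$, because $S$ is closed and $z_\xi$ is the limit of its finite truncations.

Consider an obstacle (6). If $\lambda_{A,i}$ is not constant on $J$, the obstacle contains at most one $x_\xi$. Otherwise $A=A^*$ misses $\Lambda$. Then $p_A(x_\xi+h)^2=|\xi+\eta|^2+b$ with $\eta$ and $b$ independent of $\xi$, so the obstacle contains at most two of the $x_\xi$. Thus $S\cap S'$ is large.

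**Case 2.** *Case 1 fails.*

A *crossing pair* is a pair $(D,z)$, where $D\subseteq\mathbb R^2$ is bounded, open and convex, $z\in Z_0$, and $D\times\{z\}$ meets both $O_0$ and $O_1$. A *refinement* of it is a crossing pair $(D',z+w)$ with $D'\subseteq D$. We call $w$ the *shift*.

We claim that each of the following can be achieved by refinement, with shifts that have arbitrarily small norm and vanish on any prescribed finite set.

1. The closure of $D'$ misses a given line $L$.
2. The diameter of $D'$ is as small as we wish.
3. For three given crossing pairs, no line meets all three sets $\overline{D'}$.

For 1, choose $u_j\in D\setminus L$ with $(u_j,z)\in O_j$, for $j=0,1$. If they lie on the same side of $L$, take a thin convex neighbourhood of the segment joining them, with zero shift.

Otherwise $L\cap D$ contains a nondegenerate segment $J$. Choose $K\in\mathcal I$ that contains the prescribed finite set and satisfies (F) for both points $(u_j,z)$. Since Case 1 fails, there are $\xi\in J$, an arbitrarily small $w\in Z_0$ vanishing on $K$, and $j\in\{0,1\}$ with $(\xi,z+w)\in O_j$. Move $\xi$ slightly within $D$ to the side of $L$ containing $u_{1-j}$, keeping this membership. Since $(u_{1-j},z+w)\in O_{1-j}$, a thin convex neighbourhood of the segment from $\xi$ to $u_{1-j}$ works.

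For 2, apply 1 successively to the finitely many lines of a fine square grid that meet $D$.

For 3, refine the first pair repeatedly, with small summable shifts, so that the closures shrink to a point $\xi_1$. Do the same for the second pair, after first avoiding a line through $\xi_1$. This gives a point $\xi_2\ne\xi_1$. Do the same for the third pair, after avoiding the line through $\xi_1$ and $\xi_2$. The three limit points are not collinear, so we may stop after finitely many refinements. This proves the claim.

We now construct the points $a_n$, together with crossing pairs $(D_{\theta,\rho},z_{\theta,\rho})$ for $\theta,\rho\in\{0,1\}^n$. For $n=0$, take $(D,0)$ with $D$ a sufficiently large disc.

At stage $n\ge1$, choose $a_n$ in the $n$-th column, outside the supports of all earlier shifts. By (F), we can also ensure that adding $\delta_ne_{a_n}$ to the vector of any pair from stage $n-1$ leaves it a crossing pair. For $i,j\in\{0,1\}$, assign to the index $(\theta i,\rho j)$ the pair
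$$(D_{\theta,\rho},\ z_{\theta,\rho}+j\delta_ne_{a_n}).$$
Refine these $4^n$ pairs finitely many times, so that:

- all their planar sets have diameter at most $2^{-n}$;
- no line meets the closures of the planar sets for three distinct indices;
- the total shift $w_{\theta i,\rho j}$ applied to each pair has norm at most $2^{-n}$ and vanishes on $\Gamma_n\cup\{a_1,\dots,a_n\}$.

Put $\Lambda=\{a_n:n\in\mathbb N\}$ and $\varepsilon=1$. All the shifts vanish on $\Lambda$.

For $\theta\in\{0,1\}^{\mathbb N}$ and $z=\sum_n\rho_n\delta_ne_{a_n}\in Z_\Lambda$, let $\xi_{\theta,\rho}$ be the point of $\bigcap_n\overline{D_{\theta|n,\rho|n}}$. Define
$$\varphi_\theta(z)=\Big(\xi_{\theta,\rho},\ z+\sum_{n\ge1}w_{\theta|n,\rho|n}\Big).$$
Each coordinate is changed by only finitely many shifts, so $\varphi_\theta(z)\in E$. The bounds $2^{-n}$ make $\varphi_\theta$ norm continuous. Each value is a norm limit of points of $O_0$ and also of points of $O_1$, so it belongs to $S$.

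Given $S'$, (E) now yields a point $x_\theta\in S\cap S'$ in the range of $\varphi_\theta$, for every $\theta$. For three distinct $\theta$, the planar components of these points are not collinear. An obstacle projects into a line, so it contains $x_\theta$ for at most two $\theta$. Thus $S\cap S'$ is large. ∎

### 4.4. Proof of Theorem B

Since $E$ is cosmic, it has at most $\mathfrak c$ closed sets. List the large closed sets as $(K_\nu)_{\nu<\mathfrak c}$, allowing repetitions, and list $\mathcal I$ as $(A_\nu)_{\nu<\mathfrak c}$.

We construct increasing $\mathbb Q$-subspaces $G_\nu\subseteq E$ with $|G_\nu|\le|\nu|+\aleph_0$, and nonzero reals $c_\nu$. We require that, for $\mu<\nu$, $i\in\{0,1\}$ and $x\in G_\nu$,
$$\lambda_{A_\mu,i}(x)=c_\mu\quad\Longrightarrow\quad p_{A_\mu}(x)\notin\mathbb Q.\tag{7}$$

Start with $G_0=\{0\}$ and take unions at limit stages. Given $G_\nu$, choose
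$$c_\nu\notin\lambda_{A_\nu,0}(G_\nu)\cup\lambda_{A_\nu,1}(G_\nu).$$
Consider the obstacles (6) with $A=A_\mu$ for some $\mu\le\nu$, and with $c\in c_\mu\mathbb Q$, $r\in\mathbb Q$ and $h\in G_\nu$. There are fewer than $\mathfrak c$ of them. Choose $x_\nu\in K_\nu$ outside all of them, and put $G_{\nu+1}=G_\nu+\mathbb Qx_\nu$. Every new element has the form $q(x_\nu+h)$ with $q\in\mathbb Q\setminus\{0\}$ and $h\in G_\nu$. So (7) is preserved.

Let $G=\bigcup_\nu G_\nu$. This group meets every large closed set, and it has the properties in Lemma 7.

For $A=A_\mu$, put
$$N_A=\{\xi\in\mathbb R^2:\lambda_{A,i}(\xi)\notin c_\mu(\mathbb Q\setminus\{0\})\text{ for }i=0,1\}.$$
The two functionals are linear coordinates on the plane, and each omits a dense set of values on $N_A$. So $N_A$ is zero-dimensional. Condition (7) and rational scaling give (5). By Lemma 8, $\dim G\le1$ and $\operatorname{ind}G\le2$.

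Suppose that $\operatorname{ind}G\le1$. Then $0$ has an open neighbourhood $W$ in $G$ with $W\subseteq\{|\xi|<1\}$ and $\operatorname{ind}\partial_GW\le0$. The sets
$$W\qquad\text{and}\qquad(G\setminus\overline W)\cup\{(\xi,z)\in E:|\xi|>1\}$$
are separated in $E$: neither meets the closure of the other. By hereditary normality they have disjoint open neighbourhoods $O_0,O_1$. Both meet $\mathbb R^2\times\{0\}$. Take $S,C_0,C_1$ from Lemma 9.

The set $Y=S\cap G$ lies in $\partial_GW$, so $\operatorname{Ind}Y=\operatorname{ind}Y\le0$. Choose open sets $V_j\supseteq C_j$ with disjoint closures. Split $Y$ into disjoint relatively clopen sets $Y_j\supseteq Y\cap\overline{V_j}$, for $j=0,1$. Then $C_0\cup Y_0$ and $C_1\cup Y_1$ are separated, so they have disjoint open neighbourhoods. This gives a partition $S'$ between $C_0$ and $C_1$ that misses $Y$.

Thus the large closed set $S\cap S'$ misses $G$, a contradiction. Hence $\operatorname{ind}G=2$. Since $G$ is cosmic, $\operatorname{Ind}G=2$ and $\dim G\ne0$. Therefore $\dim G=1$. ∎
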